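\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}\def\M{\mathcal M}\def\St{\mathcal S}\def\p{\mathfrak p}
\def\m{\mathbf m}\def\rk{\operatorname{rk}}\def\gr{\operatorname{gr}}
\def\Ext{\operatorname{Ext}}\def\Hom{\operatorname{Hom}}

\title{On the $p$-curvature conjecture for non-rigid Fuchsian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Katz proved Grothendieck's $p$-curvature conjecture for Fuchsian systems without accessory parameters. We fix the number of singular points and any number $a\ge2$ of accessory parameters, and prove the conjecture for all irreducible systems outside finitely many spectral types. The exponents, the positions of the singular points and the values of the accessory parameters are arbitrary. The same holds for $a=1$ if the spectral type is indivisible. For rational exponents, we show that the density of the primes with vanishing $p$-curvature tends to zero with the rank. The proof uses the middle convolution to control the symplectic volume of moduli spaces of parabolic bundles.
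\end{abstract}

\section{Introduction}

Consider a Fuchsian system $D$ of rank $N$ over a number field, with singular points $t_1,\dots,t_n=\infty$ and monodromy generators $A_1,\dots,A_n$, where $A_1\cdots A_n=1$. Suppose that the monodromy is irreducible, and write $Z(A_i)$ for the centralizer of $A_i$. The index of rigidity
$$\sum_{i=1}^n\dim Z(A_i)-(n-2)N^2=2-2a$$
defines an integer $a\ge0$, the number of {\em accessory parameters}. The irreducible local systems with the same local monodromy as $D$ depend on $2a$ moduli. Grothendieck's conjecture says that $D$ has finite monodromy if its $p$-curvature vanishes at almost all primes. By Belyi's theorem, the general conjecture reduces to the case $n=3$, see \cite{An}.

Katz \cite{K96}, Chap.~9, proved the conjecture for $a=0$. He reduced rigid systems to rank one by middle convolution and applied his theorem on Gau\ss-Manin connections \cite{K72}. Dettweiler and Reiter \cite{DR1}, \cite{DR2} made the middle convolution explicit. Using a theorem of Andr\'e \cite{An}, they obtained non-rigid examples from Lam\'e equations with finite monodromy. In these examples the accessory parameter has a special value.

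The conjecture is also known for virtually solvable monodromy (\cite{CC}, \cite{An}, \cite{Bo}) and in rank two on generic curves (\cite{PSW}). Recently, Esnault and Groechenig \cite{EG} extended Katz' theorem to their privileged local systems, in any dimension. On the punctured line these are again the rigid ones. This leaves the following question.

\medskip
\noindent{\bf Problem:} Does Katz' theorem extend to the other values of the index of rigidity?
\medskip

We show that it does, up to finitely many spectral types. Call $D$ {\em divisible} if all $A_i$ are semisimple and the multiplicities of all their eigenvalues have a common factor greater than one. The main result is the following (see Section \ref{groth}):

\begin{thm}\label{A}
For all $n\ge3$ and $a\ge1$ there is a number $N(n,a)$ with the following property. Let $D$ be an irreducible Fuchsian system with $n$ singular points, $a$ accessory parameters and rank greater than $N(n,a)$. If $a=1$, assume that $D$ is not divisible. Then Grothendieck's conjecture holds for $D$.
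\end{thm}

The bound does not depend on the exponents, the singular points, the accessory parameters or the number field. The system is not assumed to arise from geometry. If there is one system with given $n$ and $a$, then twisting and middle convolution produce others of arbitrarily large rank.

For the systems in Theorem \ref{A} we prove that infinitely many $p$-curvatures are non-zero. This is classical if some exponent is irrational. For rational exponents we prove more:

\begin{thm}\label{B}
Let $n\ge3$, $a\ge1$ and $\varepsilon>0$. Let $D$ be an irreducible Fuchsian system with $n$ singular points, $a$ accessory parameters and rational exponents, not divisible if $a=1$. If the rank of $D$ exceeds a bound $N(n,a,\varepsilon)$, then the primes $p$ such that the $p$-curvature of $D$ vanishes at some $\p\mid p$ have upper density less than $\varepsilon$.
\end{thm}

Theorem \ref{B} is false for $a=0$ and for divisible systems with $a=1$, see Remark \ref{sharp}. Our bounds are not effective. The finitely many remaining spectral types, among them that of Heun's equation, are not settled here.

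The idea of the proof is as follows. If the $p$-curvature vanishes, Frobenius descent shows that a Galois conjugate of the local monodromy is realized by an irreducible unitary local system (Section \ref{descent}). This link between Frobenius and Galois conjugation goes back to \cite{K72}, and it is also the basis of \cite{EG}. The unitary local systems in question form a moduli space of parabolic bundles of dimension $a$. If its volume is not too small, it carries a theta divisor of bounded level, which restricts the exponents strongly (Section \ref{theta}). By middle convolution, the volume is given by one of finitely many polynomials, whatever the rank (Section \ref{volume}). Equidistribution and convexity then allow us to replace the exponents by exponents with a fixed denominator (Section \ref{galois}). That case follows from the strange duality which Belkale \cite{Be2} used for rigid unitary local systems. Our use of effective divisors also owes much to his paper.

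Finally, Section \ref{appl} contains the proofs of the two theorems and consequences for Katz' form of the conjecture and for iterated convolutions of Lam\'e equations.

\section{Spectral types and the middle convolution}\label{types}

In this section we recall Katz' algorithm in the form needed later. The integers $n\ge3$ and $a\ge1$ are fixed throughout. We put $e(x)=\exp(2\pi\sqrt{-1}\,x)$.

\subsection{Definitions}

A {\em spectral type} of rank $N$ is a family $\m=(m_{ij})$ of positive integers, $1\le i\le n$, $1\le j\le r_i$, with $\sum_jm_{ij}=N$ for all $i$. We put $r=\sum r_i$. The {\em index} of $\m$ is $\sum m_{ij}^2-(n-2)N^2$. Let $\Sigma_a$ be the set of spectral types of index $2-2a$, where for $a=1$ we also require $\gcd(m_{ij})=1$.

A vector $\theta=(\theta_{ij})\in\RR^r$ is {\em admissible} if $\m\cdot\theta\in\ZZ$ and, for each $i$, the $\theta_{ij}$ are distinct modulo $\ZZ$. Let $M(\m,\theta)$ be the space of conjugacy classes of irreducible tuples $(A_1,\dots,A_n)$ with product $1$, where $A_i$ is semisimple with eigenvalues $e(\theta_{ij})$ of multiplicities $m_{ij}$. If it is not empty, it is a smooth variety of dimension $2a$. It carries the Atiyah-Bott-Goldman symplectic form $\omega$.

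The conjugate dual defines an antiholomorphic involution of $M(\m,\theta)$. Its fixed locus $R(\m,\theta)$ is a real symplectic manifold of dimension $2a$. The classes of unitary tuples form an open subset $U(\m,\theta)\subseteq R(\m,\theta)$.

\begin{defn}
The pair $(\m,\theta)$ is {\em unitary} if $U(\m,\theta)\ne\emptyset$. It is {\em primitive} if the integers $m_{ij}$ and $d=-\m\cdot\theta$ have no common factor. In this case we also call $(\m,d)$ primitive.
\end{defn}

Both notions depend only on $\theta$ modulo $\ZZ^r$. If $\ell\theta\in\ZZ^r$, the vectors $\sigma\theta$ with $\sigma\in(\ZZ/\ell)^\times$ are the {\em conjugates} of $\theta$. Primitivity passes to conjugates. For $d\in\ZZ$ we write
$$H_d=\{\theta\in\RR^r\mid d+\m\cdot\theta=0\}.$$

\subsection{Reduction to finitely many types}

\begin{prop}\label{reduction}
There is a finite set $\Sigma_a^0\subseteq\Sigma_a$ with the following property. To each $\m\in\Sigma_a$ one can attach a type $\m^0\in\Sigma_a^0$ and a linear map $b:\RR^r\to\RR^{r^0}$ with integer matrix, such that, whenever $(\m,d)$ is primitive, $\theta\in H_d$ is very general and $M(\m,\theta)\neq\emptyset$:

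i) the map $b$ is surjective and $\m^0\cdot b(x)=\m\cdot x$ for all $x$;

ii) there is a symplectic isomorphism $R(\m,\theta)\cong R(\m^0,b(\theta))$.
\end{prop}

\begin{proof}
Suppose, to simplify notation, that $m_{i1}$ is a largest multiplicity at $t_i$. Put
$$\delta=\sum_im_{i1}-(n-2)N,\qquad \mu=\sum_i\theta_{i1}.$$
Let $\Sigma_a^0$ be the set of types with $\delta\le0$. Oshima \cite{Os} proved that there are only finitely many types with $\delta\le0$, given index and $\gcd(m_{ij})=1$. The square of $\gcd(m_{ij})$ divides $2a-2$, so $\Sigma_a^0$ is finite.

Let $\delta>0$. Twist a tuple in $M(\m,\theta)$ by scalars so that $e(\theta_{i1})$ becomes $1$ for $i<n$, apply $MC_{e(\mu)}$, and undo the twist. By \cite{K96}, Chap.~6, or \cite{DR1}, this subtracts $\delta$ from $N$ and from each $m_{i1}$. The new exponents are
$$\theta'_{i1}=\theta_{i1},\quad \theta'_{ij}=\theta_{ij}+\mu\quad(i<n),\qquad
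\theta'_{n1}=\theta_{n1}-2\mu,\quad \theta'_{nj}=\theta_{nj}-\mu,$$
where $j>1$. This is an integral involution of $\RR^r$, and $\m'\cdot\theta'=\m\cdot\theta$. We discard exponents of multiplicity zero. If a multiplicity becomes negative, then $M(\m,\theta)$ is empty and there is nothing to prove.

The only integral relations satisfied by $\theta$ are the multiples of $d+\m\cdot\theta=0$. Hence $e(\mu)\ne1$, and $\theta'$ is again admissible and very general. The index and $\gcd(m_{ij})$ do not change.

Middle convolution is invertible, so we get an isomorphism $M(\m,\theta)\cong M(\m',\theta')$. It commutes with the conjugate dual, because duality and complex conjugation both replace $e(\mu)$ by its inverse. It is the reflection at the central vertex of a star-shaped quiver (\cite{CBS}), and it is symplectic by Boalch \cite{Boa}. We repeat this step until $\delta\le0$. The sequence of steps depends only on $\m$.
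\end{proof}

\section{Vanishing $p$-curvature and unitary local systems}\label{descent}

The following proposition is the only place where reduction modulo $p$ enters the proof of Theorem \ref{B}.

\begin{prop}\label{frob}
Let $D$ be an irreducible Fuchsian system over a number field, with exponents in $\frac1\ell\ZZ$. Suppose that its $p$-curvature vanishes at infinitely many primes $\p$. Then the local monodromies are semisimple, say with data $(\m,\theta)$. For all but finitely many of these $\p$, the pair $(\m,\sigma\theta)$ is unitary, where $\sigma p\equiv1\bmod\ell$.
\end{prop}

\begin{proof}
Let $B$ be the residue at $t_i$ of the logarithmic extension with exponents in $[0,1)$. The $p$-curvature of the logarithmic derivation has the value $B^p-B$ at $t_i$. So $B$ is semisimple modulo infinitely many primes, hence semisimple. The same then holds for $A_i$.

Enlarge the number field so that it contains the $t_i$, $i<n$, and the $\ell$-th roots of unity. Let $Y\to\PP^1$ be the smooth projective cover obtained by adjoining the $\ell$-th roots of $x-t_i$ for $i<n$. Its Galois group is $\Gamma=(\ZZ/\ell)^{n-1}$, and its ramification index over each $t_i$ is $\ell$. The pullback of $D$ extends to a $\Gamma$-equivariant bundle $(E,\nabla)$ with connection on $Y$, and $\deg E=0$. For $y$ over $t_i$, let $\chi_y$ be the character of the inertia group on the cotangent line. Then inertia acts on $E_y$ by the characters $\chi_y^{\ell\theta_{ij}}$, with multiplicities $m_{ij}$.

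Spread out these data. The non-zero proper subbundles of $E$ of degree $\ge0$ which are stable under $\Gamma$ and $\nabla$ form a scheme of finite type. Its generic fibre is empty, as $D$ is irreducible. So its fibre at $\p$ is empty for almost all $\p$.

Take such a $\p$, unramified and prime to $\ell$, at which the $p$-curvature vanishes. Let $k$ be an algebraic closure of the residue field and $F:Y_k\to Y'$ the relative Frobenius. By Cartier descent (\cite{K70}, Theorem 5.1), $E_k=F^*E'$ for a $\Gamma$-equivariant bundle $E'$ of degree zero. Subbundles of $E'$ pull back to $\nabla$-stable subbundles. Hence $E'$ is stable as an equivariant bundle. We have $E'_{F(y)}=E_y\otimes k$ and $\chi_{F(y)}=\chi_y^p$. Therefore inertia acts on $E'_{F(y)}$ by the characters $\chi_{F(y)}^{\sigma\ell\theta_{ij}}$.

The curve $Y'$ is a Kummer cover of the same shape as $Y$, so it lifts with its $\Gamma$-action to the Witt ring $W(k)$. Since $Y'$ is a curve and $p\nmid|\Gamma|$, the equivariant bundle $E'$ lifts too. The lift has the same inertia characters, and its geometric generic fibre is stable. Descend this fibre to a finitely generated field and embed that field in $\CC$. By the equivariant Narasimhan-Seshadri theorem (see \cite{MS}), it comes from an irreducible unitary local system on an $n$-punctured sphere. The inertia characters show that its local data are $(\m,\sigma\theta)$.
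\end{proof}

\section{Theta divisors on moduli of parabolic bundles}\label{theta}

In this section we fix $\m\in\Sigma_a$ and $d\in\ZZ$.

\subsection{Parabolic bundles}\label{facts}

Let $\M$ be the stack of vector bundles $E$ on $\PP^1_\CC$ of rank $N$ and degree $d$, with flags
$$E_{t_i}=E_{i1}\supset\dots\supset E_{i,r_i+1}=0$$
whose quotients $\gr_{ij}E=E_{ij}/E_{i,j+1}$ have dimension $m_{ij}$. It is smooth and irreducible. A subbundle $F$ inherits flags, with multiplicities $\m(F)$.

For $(\rho,w)\in\RR\times\RR^r$ define the {\em gaps}
$$g_{ij}(\rho,w)=w_{i,j+1}-w_{ij}\quad(j<r_i),\qquad g_{ir_i}(\rho,w)=\rho+w_{i1}-w_{ir_i}.$$
For each $i$ their sum is $\rho$. A {\em weight} is a vector $\theta\in H_d$ with all $g_{ij}(1,\theta)>0$. The bundle $E$ is {\em $\theta$-stable} if $\deg F+\m(F)\cdot\theta<0$ for every non-zero proper subbundle $F$. Let $\St$ be the set of weights for which the general member of $\M$ is stable. It is open in $H_d$. It is convex, because $\M$ is irreducible and the inequalities are linear in $\theta$.

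Let $\Lambda$ be the lattice of all $(\rho,w)\in\ZZ\times\ZZ^r$ with $\rho d+\m\cdot w=0$. Each element of $\Lambda$ defines a line bundle on $\M$ of {\em level} $\rho$,
$$L(\rho,w)=\det R\Gamma(E(-1))^{-\rho}\otimes\bigotimes_{i,j}\det(\gr_{ij}E)^{-w_{ij}}.$$
We use the following known results.

\begin{enumerate}
\item[(P1)] A weight $\theta$ lies in $\St$ if and only if $(\m,\theta)$ is unitary (\cite{MS}).
\item[(P2)] Every line bundle on $\M$ on which the scalar automorphisms act trivially is of the form $L(\rho,w)$ (see \cite{LS}).
\item[(P3)] Let $\theta\in\St$ be rational. The $\theta$-semistable bundles have a projective moduli space $K_\theta$ of dimension $a$. For sufficiently divisible $k>0$, the bundle $L(k,k\theta)$ descends to an ample bundle on $K_\theta$, whose sections extend to $\M$ (\cite{MS}, \cite{Te}, Section 9).
\item[(P4)] Let $(\m,d)$ be primitive. The weights which admit strictly semistable bundles lie in a locally finite union of hyperplanes of $H_d$. These divide $\St$ into open {\em chambers}. On a chamber, the moduli space is a fixed smooth projective variety $K$, identified with $U(\m,\theta)$. The form $\omega$, suitably normalized, is a K\"ahler form $\omega_\theta$ on $K$. Its class is an affine function of $\theta$, equal to $c_1(L(k,k\theta))/k$ for rational $\theta$ (\cite{MS}, \cite{BR}).
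\item[(P5)] If $h^0(\M,L^k)\ge2$ for some $k\ge1$, where $L=L(\rho,w)$, then $h^0(\M,L)\ge2$. This combines Belkale's quantum saturation theorem with the quantum form of Fulton's conjecture (\cite{Be1}, \cite{Be2}).
\end{enumerate}

\subsection{Subbundles of the general bundle}

For bundles $F,Q$ with flags, let $\Hom(F,Q)$ and $\Ext^1(F,Q)$ be the cohomology groups of the sheaf of flag-preserving homomorphisms. The difference of their dimensions is
$$\chi(F,Q)=\rk F\deg Q-\rk Q\deg F+\rk F\rk Q-\sum_i\sum_{j>k}m_{ij}(F)\,m_{ik}(Q).$$
The pairs $F\subset E$ with given $\m(F)$ and $\deg F$ form a smooth stack. The differential of its projection to $\M$ has cokernel $\Ext^1(F,E/F)$. So the general $E$ has a subbundle with these invariants if and only if this group vanishes for some pair. In that case it vanishes for a suitable subbundle of the general $E$.

Define $(2N,w^0)\in\Lambda$ by
$$w^0_{ij}=\sum_{k<j}m_{ik}-\sum_{k>j}m_{ik}-2d\,\delta_{i1},$$
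where $\delta_{i1}$ is the Kronecker symbol. The next lemma is the parabolic version of two results of Schofield \cite{Sc}; compare \cite{CB}.

\begin{lemma}\label{general}
Let $\theta\in\St$.

i) If $g$ divides $d$ and all $m_{ij}$, then $(\m/g,\theta)$ is unitary.

ii) The weight $w^0/2N$ lies in $\St$.
\end{lemma}

\begin{proof}
i) Otherwise the general bundle $E'$ with invariants $(\m/g,d/g)$ has a subbundle $F$ which violates stability and satisfies $\Ext^1(F,E'/F)=0$. The pair $F^{\oplus g}\subset E'^{\oplus g}$ has the same two properties. Then the general member of $\M$ is not $\theta$-stable, a contradiction.

ii) The gaps of $(2N,w^0)$ are the sums of two cyclically consecutive multiplicities, so they are positive. Let $E$ be general and $F$ a non-zero proper subbundle with quotient $Q$. Without changing the invariants of $F$, we may assume that $\Ext^1(F,Q)=0$. Thus $\chi(F,Q)\ge0$. Since $E$ is $\theta$-stable, its endomorphisms are scalars. Hence $\Hom(Q,F)=0$ and the extension does not split, so that $\chi(Q,F)<0$. The formula for $\chi$ gives
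$$2N\deg F+\m(F)\cdot w^0=\chi(Q,F)-\chi(F,Q)<0.\qedhere$$
\end{proof}

\subsection{A divisor of bounded level}

Now let $(\m,d)$ be primitive, let $\Omega\subseteq\St$ be a chamber and let $K$ be its moduli space. For $\theta\in\Omega$ put
$$v(\theta)=\int_K\omega_\theta^a,\qquad u(\theta)=\int_Kc_1(K)\,\omega_\theta^{a-1}.$$
By (P4), these functions extend to polynomials on $H_d$. For $\theta\in\Omega$, their values depend only on the symplectic manifold $U(\m,\theta)$.

\begin{lemma}\label{dominant}
If $L(\rho,w)$ has a non-zero section on $\M$, then all $g_{ij}(\rho,w)\ge0$. If moreover the section has a zero, then $\rho\ge1$.
\end{lemma}

\begin{proof}
Fix a general bundle and vary its flag at $t_i$. We get a non-zero section on a flag variety, so $g_{ij}\ge0$ for $j<r_i$ by the Borel-Weil theorem.

Replacing $E$ by the kernel of $E\to\gr_{i1}E$ identifies $\M$ with a stack of the same kind. It moves $\gr_{i1}$ to the end of the flag and replaces $w_{i1}$ by $w_{i1}+\rho$. So it permutes the gaps at $t_i$ cyclically, and $g_{ir_i}\ge0$ if $r_i\ge2$. Some $r_i$ is at least $2$, whence $\rho\ge0$. This also settles the points with $r_i=1$.

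If $\rho=0$, all gaps vanish. Then $L(\rho,w)=\bigotimes_i(\det E_{t_i})^{-w_{i1}}$ with $\sum w_{i1}=0$, and this bundle is trivial. Its sections are constant, since $K$ is projective and connected.
\end{proof}

The next proposition is where the hypothesis $a\ge1$ is essential.

\begin{prop}\label{divisor}
Let $\theta\in\Omega$ be rational. Then $u(\theta)>0$, and there is $(\rho,w)\in\Lambda$ with $\rho\ge1$ and
$$g_{ij}(1,\theta)\ \ge\ \frac{v(\theta)}{2a\,u(\theta)}\;g_{ij}(\rho,w)\ \ge\ 0\qquad\text{for all }i,j.$$
\end{prop}

\begin{proof}
The tangent space of $K$ at $E$ is $\Ext^1(E,E)$. So the anticanonical bundle is
$$\det R\Gamma(E^\vee\otimes E)^{-1}\otimes\bigotimes_i\bigotimes_{j>k}\det\bigl((\gr_{ij}E)^\vee\otimes\gr_{ik}E\bigr).$$
The first factor equals $\det R\Gamma(E(-1))^{-2N}\otimes(\det E_{t_1})^{2d}$. Hence the product is $L(2N,w^0)$. By Lemma \ref{general} ii) and (P3), some power of this bundle has two independent sections on $\M$, because $a\ge1$. By (P5), so has the bundle itself.

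Thus the anticanonical system of $K$ contains a pencil. Let $\Delta$ be a general member of the moving part of this pencil. Then
$$0<\omega_\theta^{a-1}\cdot\Delta\le u(\theta).$$
Put $s=v(\theta)/(2a\,u(\theta))\in\QQ$. Let $\pi:K'\to K$ resolve the pencil. Then $\Delta=\pi_*\Delta'$ for a divisor $\Delta'$ which moves without base points. The classes $\pi^*\omega_\theta$ and $s\Delta'$ are nef, and
$$(\pi^*\omega_\theta)^a>a\,(\pi^*\omega_\theta)^{a-1}\cdot s\Delta'.$$
By Siu's criterion (\cite{La}, Theorem 2.2.15), their difference is big. So $\omega_\theta-s\Delta$ is big on $K$.

For sufficiently divisible $k$, the bundle $L(k,k\theta)$ therefore has a non-zero section on $K$ which vanishes along $ks\Delta$. By (P3) it extends to $\M$. There it vanishes along $ks\bar\Delta$, where $\bar\Delta$ is the closure of $\Delta$ in $\M$. By (P2), $\mathcal O(\bar\Delta)=L(\rho,w)$ for some $(\rho,w)\in\Lambda$. Now apply Lemma \ref{dominant} to $L(\rho,w)$ and to $L(k-ks\rho,\,k\theta-ksw)$.
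\end{proof}

\section{The symplectic volume under middle convolution}\label{volume}

We combine Propositions \ref{reduction} and \ref{divisor}. The aim is a statement which is uniform in the rank.

\begin{prop}\label{uniform}
For each $\m^0\in\Sigma^0_a$ there is a finite set $\mathcal P$ of polynomials on $\RR^{r^0}$ with the following property. Let $\m\in\Sigma_a$ reduce to $\m^0$, with linear map $b$. Let $\theta\in[0,1)^r$ be rational, and let $(\m,\theta)$ be primitive and unitary. Then there are $P\in\mathcal P$ and $y\in[0,1]^{r^0}$ with $y\equiv b(\theta)\bmod\ZZ^{r^0}$, such that $s=P(y)$ is positive and:

i) for each $i$, the points $\theta_{ij}\in\RR/\ZZ$ miss an open arc of length $s$;

ii) $\m\cdot\theta=\m\cdot w/\rho$ for some $\rho\in\ZZ$ and $w\in\ZZ^r$ with $1\le\rho\le1/s$ and $|w_{ij}|\le(n+1)\rho$.
\end{prop}

\begin{proof}
We first construct $\mathcal P$. Consider the manifolds $R(\m^0,\tau)$ for admissible $\tau\in(0,1)^{r^0}$. In the coordinates $e(\tau_{ij})$ they form a semialgebraic family. The family is a real analytic submersion, since deformations of irreducible tuples are unobstructed. By Hardt's theorem \cite{Ha}, it is topologically trivial over each of finitely many connected open sets $B$, whose union is dense in the set of admissible $\tau$. Each $B$ lies in an affine hyperplane on which $\m^0\cdot\tau$ is constant.

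The compact components of the fibres over $B$ form finitely many proper analytic families of symplectic manifolds. For each such family, the integrals of $\omega^a$ and $c_1\omega^{a-1}$ are analytic functions $V$ and $W$ on $B$. Keep those pairs $(V,W)$ in which both functions are polynomials, and extend them to polynomials on $\RR^{r^0}$. Choose $C$ greater than the maximum of all $2a|W|$ on $[0,1]^{r^0}$. Let $\mathcal P$ be the set of the polynomials $V/C$.

Now let $(\m,\theta)$ be given, and put $d=-\m\cdot\theta$. Order the flags according to the size of the $\theta_{ij}$. Then $\theta\in\St$ by (P1). Choose a chamber $\Omega$ with $\theta$ in its closure, and let $K,v,u$ be as in Section \ref{theta}. The natural morphism $K\to K_\theta$ is birational, and $L(k,k\theta)$ is the pullback of an ample bundle. Hence $v(\theta)>0$.

Choose a small ball $\Omega'\subset\Omega$ close to $\theta$, and $z\in\ZZ^{r^0}$, such that $b(\Omega')-z$ lies in one of the sets $B$. If $\Omega'$ is close enough to $\theta$, then $y=b(\theta)-z$ lies in $[0,1]^{r^0}$. For very general $\theta'\in\Omega'$, the manifold $U(\m,\theta')$ is compact, connected and open in $R(\m,\theta')$. By Proposition \ref{reduction}, it is symplectically isomorphic to a compact component of $R(\m^0,b(\theta'))$. One of our finitely many families occurs for a set of $\theta'$ which is dense in some open subset of $\Omega'$. On this open subset we get
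$$v(\theta')=V(b(\theta')-z),\qquad u(\theta')=W(b(\theta')-z).$$
The affine map $b-z$ sends $H_d$ onto the hyperplane containing $B$. So $V$ and $W$ are polynomial on an open subset of $B$, and hence on $B$. The two identities then hold on all of $H_d$. We take $P=V/C$, so that $s=v(\theta)/C>0$.

For rational $\theta'\in\Omega$ close to $\theta$, we have $v(\theta')/(2a\,u(\theta'))\ge s$. Proposition \ref{divisor} gives $(\rho,w)\in\Lambda$ with $\rho\ge1$ and
$$g_{ij}(1,\theta')\ge s\,g_{ij}(\rho,w)\ge0.$$
Summing over $j$ gives $\rho\le1/s$. For each $i$, one of the integers $g_{ij}(\rho,w)$ is positive, so one of the gaps of $\theta'$ is at least $s$. Letting $\theta'$ tend to $\theta$ proves i).

The equation in ii) says that $(\rho,w)\in\Lambda$. It is unchanged if we add integers $c_i$ with $\sum c_i=0$ to the rows of $w$. So we may assume that $w_{i1}=0$, and hence $0\le w_{ij}\le\rho$, for $i\ge2$. Since $0\le\m\cdot\theta\le nN$, the weighted mean $\frac1N\sum_jm_{1j}w_{1j}$ has absolute value at most $n\rho$. The $w_{1j}$ differ from it by at most $\rho$. This proves ii).
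\end{proof}

\section{Galois conjugates of unitary local data}\label{galois}

In this section we show that, in large rank, almost no conjugates of a pair $(\m,\theta)$ are unitary.

\subsection{Exponents with a fixed denominator}

Fix $\ell\ge2$. A tuple with $A_i^\ell=1$ has a multiplicity vector $x=(x_{ik})$, where $x_{ik}$ is the multiplicity of $e(k/\ell)$ in $A_i$. Let $\mathcal C$ be the convex cone spanned by the multiplicity vectors of all unitary tuples with $A_i^\ell=1$ and product $1$, of any rank. We use the following result.

\begin{enumerate}
\item[(P6)] The cone $\mathcal C$ is a rational polyhedral cone.
\end{enumerate}

More precisely, read each row of $x/N$ as the barycentric coordinates of a point in the alcove of $SU(\ell)$. By quantum saturation and strange duality, this identifies $\mathcal C$ with the cone over the set of $n$-tuples of conjugacy classes of $SU(\ell)$ which contain matrices with product $1$, see \cite{Be1}, \cite{Be2}. That set is a rational polytope (\cite{AW}).

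The rigid analogue of the following proposition is due to Belkale \cite{Be2}.

\begin{prop}\label{fixed}
The types $\m\in\Sigma_a$ such that $(\m,\theta)$ is unitary for some $\theta\in\frac1\ell\ZZ^r$ have bounded rank.
\end{prop}

\begin{proof}
On the space of real vectors $x$ whose rows have a common sum $N(x)$, consider the symmetric form
$$(x,x')=\sum_{i,k}x_{ik}x'_{ik}-(n-2)N(x)N(x').$$
It is positive definite on the hyperplane $N(x)=0$. If $x,x'$ belong to local systems $\mathcal F,\mathcal F'$, then $(x,x')=\chi(\PP^1,j_*(\mathcal F^\vee\otimes\mathcal F'))$, where $j$ is the inclusion of the punctured line. For non-isomorphic irreducible systems only $H^1$ contributes, so $(x,x')\le0$.

By (P6), the cone $\mathcal C$ is spanned by the vectors $s_1,\dots,s_h$ of finitely many irreducible unitary tuples. It is also cut out by finitely many inequalities $f_\nu\ge0$, with integral linear forms $f_\nu$. Suppose that there is a sequence of irreducible unitary tuples with types in $\Sigma_a$ and strictly increasing ranks, all greater than the $N(s_\kappa)$. For their vectors $x$, the numbers $f_\nu(x)$ and $-(x,s_\kappa)$ are non-negative integers. By Dickson's lemma, there are a term $x$ and a later term $x'$ such that none of these numbers decreases from $x$ to $x'$.

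Then $\gamma=x'-x$ lies in $\mathcal C$, and $(\gamma,s_\kappa)\le0$ for all $\kappa$. It follows that $(x,\gamma)\le0$ and $(\gamma,\gamma)\le0$. Both numbers vanish, since $(x,x)=(x',x')=2-2a$. So the form is negative semidefinite on the span of $x$ and $\gamma$. This span meets the hyperplane $N=0$ only in $0$, and is therefore a line. Hence $x'=cx$ with $c>1$. This forces $a=1$. But then both vectors are indivisible, a contradiction.
\end{proof}

\subsection{Equidistribution}

The two lemmas below are standard in nature; for the second, compare \cite{Gl}. Both rest on the fact that the mean of the primitive $q$-th roots of unity has absolute value at most $1/\varphi(q)$.

\begin{lemma}\label{equi}
Every sequence in $(\QQ/\ZZ)^r$ has a subsequence $(x_k)$ with the following property. There is a finite union $Z$ of torsion cosets of a subtorus $\mathbb T\subseteq(\RR/\ZZ)^r$ which contains all conjugates of all $x_k$, and the uniform measures on the sets of conjugates converge to the normalized Haar measure $\nu$ on $Z$.
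\end{lemma}

\begin{proof}
By a diagonal argument we may assume that, for each character $\chi$, either $\chi(x_k)$ is eventually constant or its order tends to infinity. The characters of the first kind form a saturated subgroup of $\ZZ^r$. Let $\mathbb T$ be its annihilator. After discarding finitely many terms, all $x_k$ lie in one torsion coset of $\mathbb T$. Let $Z$ be the union of the conjugates of this coset. A character of the first kind has the same mean on $Z$ as on the conjugates of $x_k$. Any other character has mean zero on $Z$, and its mean on the conjugates of $x_k$ tends to zero.
\end{proof}

The inverse image of $Z$ in $\RR^r$ is a union of rational affine subspaces of dimension $\dim\mathbb T$. Finitely many of them meet $[0,1]^r$. We call these the {\em sheets} of $Z$.

\begin{lemma}\label{arcs}
For $s,\varepsilon>0$ there is a number $h_0$ such that, for every finite set $X\subset\QQ/\ZZ$ with more than $h_0$ elements, the proportion of conjugates $\sigma X$ which miss an open arc of length $s$ is less than $\varepsilon$.
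\end{lemma}

\begin{proof}
Choose a real trigonometric polynomial $f(x)=\sum_{|j|\le J}c_je(jx)$ with $c_0=1$ and $f\le0$ outside $(-s/2,s/2)$. Put $h=|X|$ and $S_j(\sigma)=\frac1h\sum_{x\in X}e(j\sigma x)$. If $\sigma X$ misses the arc with centre $y$, then $\sum_xf(\sigma x-y)\le0$. Hence
$$\sum_{0<|j|\le J}|c_j|\,|S_j(\sigma)|\ge1.$$
The mean of $|S_j(\sigma)|^2$ over $\sigma$ is at most $h^{-2}\sum_{x,x'}1/\varphi(q_{x,x'})$, where $q_{x,x'}$ is the order of $j(x-x')$. For each $x$, the number of $x'$ with $\varphi(q_{x,x'})\le\Phi$ is bounded in terms of $\Phi$ and $j$. So for $j\ne0$ this mean tends to zero as $h\to\infty$, uniformly in $X$. The claim follows from Chebyshev's inequality.
\end{proof}

\subsection{Arbitrary rational exponents}

\begin{thm}\label{C}
Let $\varepsilon>0$. If $\m\in\Sigma_a$ has sufficiently large rank, in terms of $n$, $a$ and $\varepsilon$, then for every rational admissible $\theta$ the proportion of conjugates $\sigma\theta$ such that $(\m,\sigma\theta)$ is unitary is less than $\varepsilon$.
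\end{thm}

\begin{proof}
Suppose that $(\m_k,\theta_k)$ is a sequence of counterexamples whose ranks tend to infinity. We pass to subsequences without changing notation.

\medskip
{\em Step 1: reduction to primitive pairs.} For $a=1$ all pairs are primitive. For $a\ge2$, let $g_k$ be the greatest common divisor of $\m_k\cdot\theta_k$ and the entries of $\m_k$. It is the same for all conjugates of $\theta_k$. The index of $\m_k/g_k$ is the negative even integer $(2-2a)/g_k^2$, so we may assume that $g_k$ is constant. By Lemma \ref{general} i), the pairs $(\m_k/g_k,\theta_k)$ are again counterexamples, for some $a'\ge2$. We may therefore assume that all pairs are primitive. We may also assume that all $\m_k$ reduce to the same $\m^0$, with linear maps $b_k$.

\medskip
{\em Step 2: the volume is rarely small.} Apply Lemma \ref{equi} to the points $\tau_k=b_k(\theta_k)\in(\QQ/\ZZ)^{r^0}$. Note that $b_k(\sigma\theta_k)=\sigma\tau_k$. For $\eta>0$, let $Z_\eta\subseteq Z$ be the union of the images of the sets
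$$\{y\in A\cap[0,1]^{r^0}\mid |P(y)|\le\eta\},$$
where $A$ runs through the sheets and $P$ through the members of $\mathcal P$ which do not vanish identically on $A$. The sets $Z_\eta$ are closed, and $\nu(Z_\eta)\to0$ as $\eta\to0$. Fix $\eta$ with $\nu(Z_\eta)<\varepsilon/2$.

Call $\sigma$ {\em good} for $k$ if $(\m_k,\sigma\theta_k)$ is unitary and $\sigma\tau_k\notin Z_\eta$. For large $k$, the proportion of good $\sigma$ is at least $\varepsilon/2$. Let $\sigma$ be good, and apply Proposition \ref{uniform} to the representative $x_{k,\sigma}$ of $\sigma\theta_k$ with coordinates in $[0,1)$. The resulting polynomial $P$ is positive at $y$, so it does not vanish identically on the sheet through $y$. As $\sigma\tau_k\notin Z_\eta$, we get $P(y)>\eta$. Thus assertions i) and ii) of that proposition hold with $s=\eta$.

\medskip
{\em Step 3: the number of eigenvalues is bounded.} By assertion i) and Lemma \ref{arcs}, the numbers $r_i$ of the types $\m_k$ are bounded. We may assume that they do not depend on $k$. Then all $x_{k,\sigma}$ lie in the same cube $[0,1)^r$, and the vectors $w/\rho$ of assertion ii) lie in a fixed finite set.

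\medskip
{\em Step 4: passage to a fixed denominator.} Apply Lemma \ref{equi} again, now to the sequence $(\theta_k)$, and let $Z$ and $\nu$ refer to this sequence. To a good $\sigma$ attach three data: the sheet which contains $x_{k,\sigma}$, the order of the coordinates in each row of $x_{k,\sigma}$, and the vector $w/\rho$. There are only finitely many possibilities, independently of $k$. So one of them occurs for a proportion at least $\varepsilon'>0$ of all $\sigma$, for every $k$ in a subsequence. Let $A$ be its sheet, and let $X_k\subset A$ be the set of the corresponding points $x_{k,\sigma}$.

All points $x\in X_k$ are ordered in the same way and give the same degree
$$d_k=-\m_k\cdot x=-\m_k\cdot w/\rho.$$
So they are weights for one and the same stack $\M$. By (P1) and the convexity of $\St$, the pair $(\m_k,x)$ is unitary for every $x$ in the convex hull of $X_k$.

We may assume that the sets $X_k$ converge to a compact set $X\subset A$ in the Hausdorff metric. By equidistribution, the image in $Z$ of every compact neighbourhood of $X$ in $A$ has measure at least $\varepsilon'$. The same follows for $X$. Hence $X$ lies in no proper affine subspace of $A$, and it contains the vertices of a simplex of dimension $\dim A$. Choose a rational point $x^*$ in the relative interior of this simplex. (If $A$ is a point, $x^*$ is that point.) Then $x^*$ lies in the convex hull of $X_k$ for all large $k$.

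Thus $(\m_k,x^*)$ is unitary for all large $k$, and $x^*$ does not depend on $k$. This contradicts Proposition \ref{fixed}.
\end{proof}

\section{Applications to the $p$-curvature conjecture}\label{appl}

\subsection{Grothendieck's conjecture}\label{groth}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume that infinitely many $p$-curvatures of $D$ vanish. By Proposition \ref{frob}, the local monodromy is given by a pair $(\m,\theta)$, and $\m\in\Sigma_a$ by hypothesis. Let $\ell$ be a denominator of $\theta$. With finitely many exceptions, the primes in question lie in those classes $\sigma^{-1}\in(\ZZ/\ell)^\times$ for which $(\m,\sigma\theta)$ is unitary. Now apply Theorem \ref{C} and the equidistribution of primes in arithmetic progressions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $N(n,a)=N(n,a,\frac12)$. If almost all $p$-curvatures of $D$ vanish, then its exponents are rational (\cite{K70}, Theorem 13.0). By Theorem \ref{B}, its rank is at most $N(n,a)$. So in larger rank, infinitely many $p$-curvatures are non-zero.
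\end{proof}

\begin{rem}\label{sharp}
In the cases excluded from Theorem \ref{B} there are systems of unbounded rank with finite monodromy. Almost all their $p$-curvatures vanish.

For $a=0$, take the hypergeometric systems with symmetric monodromy group in \cite{BH}. For $a=1$, let $P,Q$ be clock and shift matrices of size $k$. Then $PQ^{-1}P^{-1}Q=\zeta^2$ for a root of unity $\zeta$. Choose a root of unity $\alpha$ with $\alpha^{2k}\ne1$, and put
$$A_i=\begin{pmatrix}0&B_i\\B_i^{-1}&0\end{pmatrix},\qquad (B_1,B_2,B_3,B_4)=(1,\ \alpha P,\ \alpha\zeta PQ,\ Q).$$
The tuple $(A_1,A_2,A_3,\zeta^{-1}A_4)$ has product $1$ and generates a finite irreducible group. All its multiplicities equal $k$, so it has $a=1$ and is divisible for $k\ge2$.
\end{rem}

\subsection{Katz' conjecture}

Katz \cite{K82} conjectured that the Lie algebra $\mathfrak g$ of the differential Galois group is the smallest algebraic Lie algebra whose reductions contain almost all $p$-curvatures.

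\begin{cor}
Let $D$ be as in Theorem \ref{A}. If the image of $\mathfrak g$ in $\mathfrak{pgl}_N$ is simple, then Katz' conjecture holds for $D$.
\end{cor}

\begin{proof}
The algebra $\mathfrak g$ is reductive, so it is either a simple algebra $\mathfrak s$ or the sum of such an algebra and the scalars. By the proof of \cite{K82}, Theorem 10.2, it suffices to prove Grothendieck's conjecture for every subquotient $D'$ of a tensor construction on $D$. Suppose that almost all $p$-curvatures of $D'$ vanish. Let $\mathfrak h$ be the kernel of the action of $\mathfrak g$ on $D'$. It is an ideal whose reductions contain almost all $p$-curvatures of $D$.

If $\mathfrak h$ consisted of scalars, then the twist of $D$ with traceless residues would have almost all $p$-curvatures zero. This is excluded by the proof of Theorem \ref{A}. So $\mathfrak s\subseteq\mathfrak h$. If $\mathfrak h=\mathfrak s$, then almost all $p$-curvatures of $\det D$ vanish. In that case $\det D$ has rational exponents, and $\mathfrak g=\mathfrak s$. In all cases $\mathfrak h=\mathfrak g$, so $D'$ has finite monodromy.
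\end{proof}

\subsection{Iterated convolutions of Lam\'e equations}

The examples of \cite{DR2} start from a Lam\'e equation with finite monodromy. For iterated convolutions of large rank on a fixed number of points, this assumption can be dropped.

\begin{cor}
Let $D_0$ be an irreducible system of rank two with exactly four non-scalar local monodromies, for example a Lam\'e or Heun equation with these properties and any accessory parameter. Let $D$ be a Fuchsian system over a number field, with $n$ singular points, whose monodromy is obtained from that of $D_0$ by twists and middle convolutions. If the rank of $D$ exceeds $N(n,1)$, then Grothendieck's conjecture holds for $D$.
\end{cor}

\begin{proof}
Twists and middle convolutions preserve irreducibility and the index of rigidity, so $D$ has $a=1$. By the formulas for the local monodromy in \cite{K96}, Chap.~6, they also preserve the greatest common divisor of the numbers $\rk\,(A_i-\xi)^j$, where $\xi\in\CC$ and $j\ge0$. For $D_0$ this divisor is $1$. So $D$ is not divisible, and Theorem \ref{A} applies.
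\end{proof}

\end{document}
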